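\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{recall}[thm]{Recall}

\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\PR}{\mathrm{Pr}}
\newcommand{\hPR}{\widehat{\mathrm{Pr}}}
\newcommand{\Bord}{\mathrm{Bord}^{\mathrm{fr}}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\unit}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
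\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lan}{Lan}
\DeclareMathOperator*{\colim}{colim}

\title{A dualizability theorem for $(\infty,n)$-categories with adjoints}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$(\infty,n)$-categories, adjoints, enriched presheaves, full dualizability, topological field theories.}
\subjclass[2020]{18N65; 18D20; 57R56.}

\begin{document}

\begin{abstract}
Presheaves on a category always form a dualizable object among cocomplete categories. Presheaves on a rigid monoidal, respectively rigid braided, category are $2$-dualizable, respectively $3$-dualizable. These facts underlie the field theories built from tensor categories in low dimensions.

We prove the corresponding statement in every dimension. For an $(\infty,n)$-category with adjoints, enriched in any presentably symmetric monoidal $\infty$-category, the homotopy coherent presheaves on it form an $n$-dualizable object, and every functor induces an $n$-times adjunctible morphism. No finiteness or semisimplicity is assumed. Through the cobordism hypothesis, every such category thus defines a fully extended framed $n$-dimensional topological field theory, and the orthogonal group $O(n)$ acts on such categories up to Morita equivalence.
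\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{The coherence of adjoints}

An adjunction between ordinary categories is a finite amount of data. In a homotopy coherent setting the triangle identities become cells, which satisfy relations of their own. Riehl and Verity \cite{RV} showed that the resulting infinite tower is nevertheless determined by the left adjoint alone. In an $(\infty,n)$-category a second kind of growth sets in, since units and counits may have adjoints, whose units and counits may again have adjoints. An $(\infty,n)$-category \emph{has adjoints} if this process never stops below the top dimension. After delooping, examples include $E_n$-algebras, rigid monoidal categories, and braided monoidal $2$-categories with duals.

This algebra is expected to be geometric. A cell with all adjoints can be bent in any direction. So an $(\infty,n)$-category $C$ with adjoints should label diagrams on any framed $n$-manifold, and thereby define a fully extended topological field theory. This expectation is behind the skein theory of Walker and Morrison--Walker \cite{Wal,MW} and the program of Ayala--Francis \cite{AF}. There are two ways to realize it.
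\begin{enumerate}[leftmargin=.8cm]
\item[(I)] One can build the theory directly from spaces of labelled diagrams. This needs a graphical calculus for $(\infty,n)$-categories with adjoints, which is conjectural for general $n$.
\item[(II)] One can attach to $C$ an object of a symmetric monoidal higher category, prove that this object is $n$-dualizable, and apply the cobordism hypothesis \cite{Lur}.
\end{enumerate}
This paper carries out (II).

\subsection*{Homotopy coherent diagrams and their dualizability}

The natural candidate in (II) is the category of homotopy coherent diagrams on $C$. The nerve of Moser, Rasekh and Rovelli \cite{MRR} identifies such diagrams with enriched functors. Among their motivations are coherent structures such as adjunctions, the Yoneda embedding, and weighted limits. We work on the enriched side of their comparison, where these three tools can be combined. Taking enriched presheaves once in each dimension produces an object $\cP C$ of Stefanich's symmetric monoidal $(\infty,n+1)$-category $\PR_n$ of presentable $n$-categories \cite{Ste}.

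For $n=1$ this is the usual presheaf category, which is always dualizable. For larger $n$, dualizability results of this kind are known in the following cases, several of them phrased in Morita categories.
\begin{enumerate}[leftmargin=.6cm]
\item \textbf{Algebras:} Every $E_n$-algebra is $n$-dualizable \cite{Lur,GS}. Here $C$ has no non-trivial cells below the top dimension, so adjoints play no role.
\item \textbf{Rigid categories:} Douglas, Schommer-Pries and Snyder \cite{DSPS} proved that finite tensor categories are $2$-dualizable. Brochier, Jordan and Snyder \cite{BJS} removed the finiteness assumption and proved $3$-dualizability in the braided case. These proofs construct the required adjoints one at a time.
\item \textbf{Separable categories:} Gaiotto and Johnson-Freyd \cite{GJF} obtain fully dualizable objects in all dimensions by condensation, and D\'ecoppet \cite{Dec} treats fusion $2$-categories. These results reach one dimension higher, under strong finiteness and separability assumptions.
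\end{enumerate}
To our knowledge, the case of a general $(\infty,n)$-category with adjoints has not been settled for any $n\geq 3$.

\subsection*{A dualizability theorem in all dimensions}

Fix a presentably symmetric monoidal $\infty$-category $\cV$, such as spaces, vector spaces, chain complexes or spectra. We prove the following in Theorems~\ref{thm:functors} and~\ref{thm:main}.

\begin{thm*}
Let $n\geq 1$ and let $C$ be a small $\cV$-enriched $(\infty,n)$-category with adjoints. Then $\cP C$ is $n$-dualizable in $\PR_n$. For every functor $F\colon C\to D$ between two such categories, the induced morphism $\cP C\to\cP D$ is $n$-times right adjunctible.
\end{thm*}

The theorem is unconditional. Together with the cobordism hypothesis it has the following consequences.
\begin{enumerate}[leftmargin=.6cm]
\item \textbf{Field theories:} Every such $C$ defines a fully extended framed $n$-dimensional field theory. It depends functorially on $C$, and each object of $C$ gives a boundary condition (Corollary~\ref{cor:tft}).
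\item \textbf{Monoidal higher categories:} Every $E_k$-monoidal $(\infty,m)$-category with duals defines such a theory in dimension $k+m$. The case $k=m=2$ is the kind of input used for invariants of $4$-manifolds coming from link homology \cite{MWW}.
\item \textbf{Orthogonal symmetry:} Lurie predicted that $O(n)$ acts on $(\infty,n)$-categories with adjoints \cite[Remark 4.4.10]{Lur}; see also \cite{Dag}. We obtain this action up to Morita equivalence (Corollary~\ref{cor:action}), with a full rotation acting by double adjoints. For Cauchy complete rigid $E_k$-monoidal $\infty$-categories we obtain an action of $O(k+1)$ on the categories themselves (Corollary~\ref{cor:rigid}).
\end{enumerate}
We do not identify the field theories with the skein theories of approach (I). Nor do we lift the $O(n)$-action from Morita classes to arbitrary $(\infty,n)$-categories with adjoints.

\subsection*{Descent calculus}

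The number of adjoints needed for $n$-dualizability grows exponentially with $n$, so we do not write them down. Instead we show that their existence descends along \emph{covers}, that is, along morphisms with a conservative right adjoint (Corollary~\ref{cor:descent}).

\begin{thm*}
Let $N\to M$ be a cover in $\PR_n$ that is $n$-times right adjunctible. If $N$ is $n$-dualizable, then so is $M$.
\end{thm*}

The induction closes because the counit of a cover is a cover one dimension higher. The main theorem follows by covering $\cP C$ with presheaves on the space of objects of $C$.

The closest earlier idea is condensation \cite{GJF}, where the last of the iterated counits is required to split. We replace that splitting by a bar construction. We also use that Kleisli and Eilenberg--Moore objects agree in the presence of local colimits, which goes back to Carboni, Kasangian and Walters \cite{CKW}.

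\section{Preliminaries and background}

In this section we recall enriched $n$-categories in \S\ref{sub:enriched}, presentable $n$-categories in \S\ref{sub:presentable}, and presheaves in \S\ref{sub:presheaves}. In \S\ref{sub:adjunctible} we collect the elementary properties of adjunctible cells. From now on \emph{category} means $\infty$-category and \emph{$j$-category} means $(\infty,j)$-category.

\subsection{Enriched $n$-categories}\label{sub:enriched}

\begin{notation}
Set $\Cat_0=\cV$. For $j\geq1$ let $\Cat_j$ be the presentably symmetric monoidal category of small $\Cat_{j-1}$-enriched categories in the sense of \cite{GH}. We call its objects \emph{enriched $j$-categories}. When $\cV$ is the category of spaces, $\Cat_j$ is presented by the enriched model of \cite{BR,MRR}; see \cite{Hau15}.

We write $\iota C$ for the space of objects of $C$, and $C^{\op}$ for the result of reversing the $1$-cells only. A space $X$ is regarded as an enriched $j$-category by taking the colimit over $X$ of the unit of $\Cat_j$.
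\end{notation}

\begin{defn}
An enriched $j$-category \emph{has adjoints} if, for $0<k<j$, every $k$-cell has both a left and a right adjoint.
\end{defn}

\begin{lemma}\label{lem:closure}
Spaces have adjoints. Having adjoints is preserved by passing to opposites, hom-categories, tensor products and small colimits.
\end{lemma}

\begin{proof}
The claims about opposites and hom-categories are clear. For $k<j$, every $k$-cell of $C\otimes D$ is equivalent to a pair of $k$-cells, which settles tensor products.

Every enriched $j$-category has a largest subcategory with adjoints. It is obtained by discarding $k$-cells for $0<k<j$, and keeping the $\cV$-valued hom objects between the remaining $(j-1)$-cells; compare \cite[\S2.3]{Lur}. This construction is right adjoint to the inclusion of the categories with adjoints, so these are closed under colimits. As the unit has adjoints, so does every space.
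\end{proof}

\subsection{Presentable $n$-categories}\label{sub:presentable}

Let $\kappa$ be the cardinality of the universe of small sets. Let $\Cat^{\mathrm{coc}}$ be the symmetric monoidal category of large categories with small colimits, and functors preserving these colimits.

\begin{recall}[{\cite{Ste}}]
Set $\PR_0=\cV$ and $\hPR_0=\Ind_\kappa(\cV)$. For $j\geq1$ set
\[\hPR_j=\Mod_{\PR_{j-1}}(\Cat^{\mathrm{coc}}),\]
and let $\PR_j\subseteq\hPR_j$ consist of the $\kappa$-compact objects. Then $\hPR_j\simeq\Ind_\kappa(\PR_j)$ is closed symmetric monoidal, with unit $\unit=\PR_{j-1}$ and internal hom $[-,-]$. The subcategory $\PR_j$ is closed under tensor products and small colimits. In particular, $\PR_1$ is the usual category of presentable $\cV$-modules.
\end{recall}

We call the objects of $\hPR_j$ \emph{cocomplete $j$-categories}. Such an object $M$ is enriched in $\hPR_{j-1}$, with $\Hom(x,y)$ representing the functor $K\mapsto\Map_M(K\otimes x,y)$ on $\PR_{j-1}$. By induction, $M$ has an underlying $j$-category.

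\begin{recall}\label{rec:cocomplete}
Let $M$ be a cocomplete $j$-category. The following properties come from the description of hom objects just given.
\begin{enumerate}[label=(\alph*),leftmargin=.8cm]
\item We have $\Hom(\colim_i x_i,y)\simeq\lim_i\Hom(x_i,y)$ in $\hPR_{j-1}$. Limits in $\hPR_j$ are computed on underlying $j$-categories.
\item A morphism of $\hPR_j$ induces morphisms of $\hPR_{j-1}$ on hom objects. Whiskering with a $1$-cell of $M$ is also a morphism of $\hPR_{j-1}$. For $j\geq2$, both therefore preserve small colimits in hom-categories.
\item For $j\geq2$, the category $M$ is tensored over small categories, so it has all small colimits weighted in categories. In particular, every monad $T$ on an object $x$ has a \emph{Kleisli object} $q\colon x\to y$. This means that, naturally in $t$, the functor $-\circ q$ identifies $\Hom(y,t)$ with the algebras for the monad $-\circ T$ on $\Hom(x,t)$.
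\item As the unit of $\hPR_{j+1}$, the category $\PR_j$ is a symmetric monoidal cocomplete $(j+1)$-category with hom objects $[-,-]$. It is the endomorphism object of $\unit\in\PR_{j+1}$, and composition of endomorphisms is the tensor product of $\PR_j$.
\end{enumerate}
\end{recall}

\subsection{Presheaves}\label{sub:presheaves}

We define functors $\cP\colon\Cat_j\to\PR_j$ by induction. For $j=0$ take the identity. For $j\geq1$, apply $\cP$ to the hom objects of $C$, and let $\cP C$ be the category of $\PR_{j-1}$-valued enriched presheaves on the result. We use the following standard facts on enriched presheaves \cite{Hin,Hin23,Hei,Ber,RZ}, with $\hPR_{j-1}$ as the enriching category.

\begin{recall}\label{rec:presheaves}
Let $j\geq1$.
\begin{enumerate}[label=(\alph*),leftmargin=.8cm]
\item The functor $\cP$ is symmetric monoidal and preserves small colimits. The Yoneda functor $y$ satisfies $\Hom(yc,yc')\simeq\cP(C(c,c'))$.
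\item For $B\in\Cat_j$ and $M\in\hPR_j$, the objects of $[\cP B,M]$ are the enriched functors $B\to M$. A morphism between them is invertible if and only if it is so at every object of $B$. The hom object $\Hom(K,L)$ is the totalization of a cosimplicial object with terms
\[T^r(K,L)=\lim_{b_0,\dots,b_r\in\iota B}\Big[\textstyle\bigotimes_{i=1}^r\cP(B(b_{i-1},b_i)),\ \Hom(Kb_0,Lb_r)\Big].\]
The first and last cofaces use the functors $K$ and $L$, respectively. The other structure maps use composition and identities in $B$.
\item The object $\cP C$ has dual $\cP(C^{\op})$, with $\ev(yc\otimes yc')\simeq\cP(C(c',c))$. Consequently
\[[\cP C,\cP D]\simeq[\cP(C\otimes D^{\op}),\PR_{j-1}],\]
where a morphism $K\colon\cP C\to\cP D$ has \emph{value} $\Hom(yd,Kyc)$ at $(c,d)$.
\item For $F\colon C\to D$, the morphism $F_!=\cP F$ has a right adjoint $F^*$ in $\PR_j$, given by restriction. The value of the unit at $(c,c')$ is $\cP$ applied to $C(c',c)\to D(Fc',Fc)$. If $C$ is a space $X$, the value of the counit at $(d,d')$ is $\cP$ applied to the composition functor
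\[\colim_{x\in X}\ D(Fx,d)\otimes D(d',Fx)\longrightarrow D(d',d).\]
\end{enumerate}
\end{recall}

\subsection{Adjunctible cells}\label{sub:adjunctible}

We write $f^R$ and $f^L$ for the adjoints of a cell $f$, and $\eta_f$ and $\eps_f$ for the unit and counit of $f\dashv f^R$. Juxtaposition denotes composition of $1$-cells and whiskering.

\begin{recall}\label{rec:adjoints}
In a $2$-category, a $1$-cell $f\colon y\to z$ has a right adjoint if and only if each functor $f\circ-\colon\Hom(t,y)\to\Hom(t,z)$ has a right adjoint, and these right adjoints commute with precomposition via the canonical maps. A $2$-cell $fg\to\id$ is a counit if and only if it induces equivalences $\Map(p,gh)\simeq\Map(fp,h)$ for all $p\colon t\to y$ and $h\colon t\to z$.

Adjunction data extending a given left adjoint are unique \cite{RV}. Hence a $1$-cell in a limit of $2$-categories has a right adjoint if and only if each of its components does.
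\end{recall}

\begin{defn}[{\cite[\S7]{JFS}}]
Every cell of positive dimension is \emph{$0$-adjunctible} and \emph{fully $0$-adjunctible}. A cell $f$ is:
\begin{itemize}[leftmargin=.6cm]
\item \emph{$(m+1)$-adjunctible} if it has a right adjoint and $\eta_f,\eps_f$ are $m$-adjunctible;
\item \emph{fully $(m+1)$-adjunctible} if it belongs to a chain of adjunctions $\cdots\dashv f^L\dashv f\dashv f^R\dashv\cdots$, infinite in both directions, whose units and counits are all fully $m$-adjunctible.
\end{itemize}
An object of a symmetric monoidal higher category is \emph{$n$-dualizable} if it has a dual, with fully $(n-1)$-adjunctible evaluation and coevaluation.
\end{defn}

Thus ``$m$-adjunctible'' abbreviates ``$m$-times right adjunctible''.

\begin{lemma}\label{lem:basic}
The $m$-adjunctible cells are preserved by functors, include the invertible cells, and are closed under composition. The property does not depend on the choice of adjunction data. If $f$ is $(m+1)$-adjunctible, then $f^R$ is $m$-adjunctible.
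\end{lemma}

\begin{proof}
We induct on $m$. The first claims hold because the unit and counit of a composite are composites of whiskered units and counits, and two choices of adjunction data differ by invertible cells.

For the last claim let $m\geq1$. Taking right adjoints in the triangle identities shows that $\eps_f^R$ and $\eta_f^R$ are the unit and counit of an adjunction $f^R\dashv f$. They are $(m-1)$-adjunctible by induction.
\end{proof}

The next lemma is known in various forms \cite{JFS,Ara,SS}. We include the proof.

\begin{lemma}\label{lem:full}
Let $m\geq2$. If $f$ and $f^R$ are $m$-adjunctible, then $f$ is fully $m$-adjunctible.
\end{lemma}

\begin{proof}
Write $\eta=\eta_f$ and $\eps=\eps_f$. As above, $\eps^R$ and $\eta^R$ exhibit $f^R\dashv f$. So the four cells $\eta,\eps,\eta^R,\eps^R$ are $(m-1)$-adjunctible, and they are the units and counits of the chain $\cdots\dashv f\dashv f^R\dashv f\dashv\cdots$.

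Repeating the argument, $\eta^{RR}$ and $\eps^{RR}$ exhibit $f\dashv f^R$. Hence they differ from $\eta$ and $\eps$ by composition with invertible cells. Consider all cells obtained from the four by composing with invertible cells. This class consists of $(m-1)$-adjunctible cells and is closed under left and right adjoints. Its members are therefore fully $(m-1)$-adjunctible: directly if $m=2$, and by induction if $m>2$.
\end{proof}

\begin{recall}\label{rec:mates}
Let $a,b$ be objects of a cocomplete $j$-category. For $g\colon a\to b$ with a right adjoint, we have $\Hom(p,g^R)\simeq\Hom(gp,\id_b)$, naturally in $p\colon b\to a$. By the Yoneda lemma, $g\mapsto g^R$ is a fully faithful functor from the $1$-cells in $\Hom(a,b)^{\op}$ that have right adjoints to $\Hom(b,a)$. It sends $\beta\colon w\to g$ to its \emph{mate} $\beta^\sharp\colon g^R\to w^R$, which satisfies
\begin{equation}\label{eq:mates}
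\eps_w\circ w\beta^\sharp\simeq\eps_g\circ\beta g^R
\qquad\text{and}\qquad
\beta^\sharp g\circ\eta_g\simeq w^R\beta\circ\eta_w.
\end{equation}
\end{recall}

\section{Covers and descent of adjunctibility}\label{sec:descent}

In this section we develop the descent calculus. We introduce covers in \S\ref{sub:covers}, show that they can be cancelled in \S\ref{sub:cancel}, and prove the descent theorem in \S\ref{sub:descent}. Each of the two inductions starts from the existence of a single adjoint. These two base cases are postponed to Section~\ref{sec:existence}.

\subsection{Covers}\label{sub:covers}

Let $M$ be a cocomplete $j$-category with $j\geq2$. An adjunction $u\dashv v$ in $M$, with $u\colon x\to y$, has a bar construction \cite{RV}. This is an augmented simplicial object $(uv)^{\bullet+1}\to\id_y$ in $\End(y)$.

\begin{defn}
A $1$-cell $u\colon x\to y$ of $M$ is a \emph{cover} if it has a right adjoint $v$ and the map $|(uv)^{\bullet+1}|\to\id_y$ is invertible.
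\end{defn}

\begin{lemma}\label{lem:cover}
For an adjunction $u\dashv v$ in $M$, the following are equivalent:
\begin{enumerate}[label=(\roman*),leftmargin=.9cm]
\item $u$ is a cover;
\item $v\circ-\colon\Hom(t,y)\to\Hom(t,x)$ is conservative for every $t$;
\item $-\circ u\colon\Hom(y,t)\to\Hom(x,t)$ is conservative for every $t$.
\end{enumerate}
In this case the functors in \textup{(ii)} and \textup{(iii)} are monadic.
\end{lemma}

\begin{proof}
The bar construction splits after whiskering with $v$ on the left or with $u$ on the right. Whiskering preserves realizations, so each of (ii) and (iii) implies (i).

Assume (i). A $2$-cell $\phi$ with $v\phi$ invertible is the realization of the invertible cells $(uv)^{\bullet+1}\phi$. This gives (ii), and (iii) is similar. Both functors have left adjoints and preserve realizations, so they are monadic by \cite[Theorem 4.7.3.5]{HA}.
\end{proof}

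\begin{lemma}\label{lem:stable}
Covers are closed under composition and are preserved by morphisms of $\hPR_j$. If $j\geq3$, $u\colon x\to y$ is a cover, and $\eps_u$ has a right adjoint, then $\eps_u$ is a cover in $\End(y)$.
\end{lemma}

\begin{proof}
The first claim follows from Lemma~\ref{lem:cover}, and the second from Recall~\ref{rec:cocomplete}(b). For the last, let $\phi\in\End(y)$. By Recall~\ref{rec:cocomplete}(a), the category $\Hom(\id_y,\phi)$ is the totalization of $\Hom((uv)^{\bullet+1},\phi)$. Precomposition with $\eps_u$ is the projection to the zeroth term, so it is conservative.
\end{proof}

\begin{lemma}\label{lem:kleisli}
The Kleisli object $q\colon x\to y$ of a monad $T$ in $M$ is a cover, and $q^Rq\simeq T$ as monads.
\end{lemma}

\begin{proof}
The forgetful functor $-\circ q$ is conservative. Its left adjoint, the free algebra functor, is natural in $t$. By the Yoneda lemma this left adjoint is precomposition with a right adjoint of $q$, and the induced monad on $x$ is $T$. Now apply Lemma~\ref{lem:cover}.
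\end{proof}

\begin{lemma}\label{lem:matecover}
Let $j\geq3$ and $m\geq1$, and let $g,w\colon a\to b$ be $1$-cells of $M$ with right adjoints. If $\alpha\colon g\to w$ is an $m$-adjunctible cover with right adjoint $\beta$, then $\beta^\sharp\colon g^R\to w^R$ is an $m$-adjunctible cover.
\end{lemma}

\begin{proof}
The functor of Recall~\ref{rec:mates} reverses the $1$-cells of $\Hom(a,b)$ and preserves the direction of its higher cells. So it takes $\alpha\dashv\beta$ to an adjunction $\beta^\sharp\dashv\alpha^\sharp$. The equivalences $\End(g)\simeq\End(g^R)$ and $\End(w)\simeq\End(w^R)$ identify the units and counits of the two adjunctions. They also identify the two bar constructions, up to reversing the simplicial direction.
\end{proof}

\subsection{Cancelling a cover}\label{sub:cancel}

\begin{prop}\label{prop:cancel}
Let $M$ be a cocomplete $j$-category and $1\leq m\leq j-1$. Let $u\colon x\to y$ be an $m$-adjunctible cover and $f\colon y\to z$ a $1$-cell. If $fu$ is $m$-adjunctible, then so is $f$.
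\end{prop}

\begin{proof}
By Proposition~\ref{prop:base1}, the cell $f$ has a right adjoint. This settles the case $m=1$. Let $m\geq2$ and argue by induction, for all $M$ at once.

Write $v=u^R$ and $\eps=\eps_u$. By Lemma~\ref{lem:stable}, the counit $\eps$ and all its whiskerings are $(m-1)$-adjunctible covers. The composite adjunction $fu\dashv vf^R$ has
\[\eps_{fu}=\eps_f\circ f\eps f^R\qquad\text{and}\qquad\eta_{fu}=v\eta_fu\circ\eta_u,\]
and both cells are $(m-1)$-adjunctible by assumption. The first formula and the induction hypothesis in $\End(z)$ show that $\eps_f$ is $(m-1)$-adjunctible.

For the unit, consider the composite
\[uv\xrightarrow{\ u\eta_{fu}v\ }uvf^Rfuv\xrightarrow{\ \eps f^Rfuv\ }f^Rfuv\xrightarrow{\ f^Rf\eps\ }f^Rf.\]
It is $(m-1)$-adjunctible by Lemma~\ref{lem:basic}. By the interchange law it equals $\eta_f\circ\eps\circ\eps uv\circ u\eta_uv$, which is $\eta_f\circ\eps$ by a triangle identity. The induction hypothesis in $\End(y)$, applied to the cover $\eps$, shows that $\eta_f$ is $(m-1)$-adjunctible.
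\end{proof}

\subsection{Descent along a cover}\label{sub:descent}

In the next result the cover lives one dimension above the cell that we study.

\begin{thm}\label{thm:descent}
Let $M$ be a cocomplete $j$-category and $1\leq m\leq j-2$. Let $g,w\colon a\to b$ be $1$-cells, and let $\alpha\colon g\to w$ be an $m$-adjunctible cover in $\Hom(a,b)$. If $g$ is $m$-adjunctible, then so is $w$.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:base2}, the cell $w$ has a right adjoint. This settles the case $m=1$. Let $m\geq2$ and argue by induction, for all $M$ at once. The right adjoint $\beta$ of $\alpha$ is $(m-1)$-adjunctible by Lemma~\ref{lem:basic}. Its mate $\beta^\sharp$ is an $m$-adjunctible cover by Lemma~\ref{lem:matecover}.

We first treat the counit. By Lemma~\ref{lem:stable}, the composite
\[gg^R\xrightarrow{\ \alpha g^R\ }wg^R\xrightarrow{\ w\beta^\sharp\ }ww^R\]
is an $m$-adjunctible cover in $\End(b)$. By \eqref{eq:mates}, its composite with $\eps_w$ is $\eps_g\circ\beta g^R\circ\alpha g^R$, which is $(m-1)$-adjunctible. Hence $\eps_w$ is $(m-1)$-adjunctible by Proposition~\ref{prop:cancel}.

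We now treat the unit. Let $\gamma$ be the $(m-1)$-adjunctible composite
\[\id_a\xrightarrow{\ \eta_g\ }g^Rg\xrightarrow{\ \beta^\sharp g\ }w^Rg\xrightarrow{\ w^R\alpha\ }w^Rw.\]
Consider the morphism of $\hPR_{j-2}$
\[\End(w)\longrightarrow\Hom(\id_a,w^Rw),\qquad\lambda\longmapsto w^R\lambda\circ\eta_w.\]
It sends $\id_w$ to $\eta_w$, and by \eqref{eq:mates} it sends $\alpha\circ\beta$ to $\gamma$. By Lemma~\ref{lem:stable}, the counit $\eps_\alpha\colon\alpha\circ\beta\to\id_w$ is an $(m-1)$-adjunctible cover, and so is its image $\gamma\to\eta_w$. The induction hypothesis, applied to the $1$-cells $\gamma$ and $\eta_w$ of $\End(a)$, shows that $\eta_w$ is $(m-1)$-adjunctible.
\end{proof}

By Lemma~\ref{lem:cover}, a morphism of $\PR_n$ is a cover if and only if it has a right adjoint in $\PR_n$ whose underlying functor is conservative.

\begin{cor}\label{cor:descent}
Let $n\geq1$ and let $N\to M$ be an $n$-adjunctible cover in $\PR_n$. Suppose that $N$ has a dual, with $(n-1)$-adjunctible evaluation and coevaluation; for instance, suppose that $N$ is $n$-dualizable. Then $M$ is $n$-dualizable.
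\end{cor}

\begin{proof}
By Recall~\ref{rec:cocomplete}(d), we may regard $N$ and $M$ as $1$-cells $\unit\to\unit$ in the cocomplete $(n+2)$-category $\PR_{n+1}$. Adjoints of such $1$-cells are duals. So $N$ is an $n$-adjunctible $1$-cell, and by Theorem~\ref{thm:descent} so is $M$. For $n=1$ this is the claim.

The evaluation and coevaluation of $M^\vee$ are those of $M$, composed with the symmetry. Hence $M^\vee$ is an $n$-adjunctible $1$-cell as well. For $n\geq2$ we conclude by Lemma~\ref{lem:full}.
\end{proof}

\section{Functors induce adjunctible morphisms}

This section proves the second half of the main theorem. In \S\ref{sub:pointwise} we show that adjoints in a category of diagrams can be detected objectwise. In \S\ref{sub:functors} we apply this to the unit and counit of $F_!\dashv F^*$.

\subsection{Adjoints in diagram categories}\label{sub:pointwise}

For $1$-cells, the following is a version of the fact that lax transformations out of a category with adjoints are strong. Compare \cite[Chapter 1, \S9]{GR} and \cite{Hau21}.

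\begin{prop}\label{prop:pointwise}
Let $j\geq2$, let $B$ be an enriched $j$-category in which every $1$-cell has a left adjoint, and let $M$ be a cocomplete $j$-category. A cell of $[\cP B,M]$ of positive dimension is $m$-adjunctible if its value at every object of $B$ is $m$-adjunctible.
\end{prop}

\begin{proof}
The values of a unit or counit are units or counits of the values. By induction on $m$, it therefore suffices to show that a $k$-cell has a right adjoint if all its values do. We use the cosimplicial objects $T^\bullet$ of Recall~\ref{rec:presheaves}(b).

Let $k\geq2$. A $k$-cell is a $(k-1)$-cell in the totalization of some $T^\bullet(K,L)$. Its component in $T^0=\lim_b\Hom(Kb,Lb)$ has a right adjoint by Recall~\ref{rec:adjoints}. Its component in $T^r$ is the image of this one under a functor $T^0\to T^r$, so it has a right adjoint too. By Recall~\ref{rec:adjoints} again, so does the cell itself.

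Let $k=1$, and let $\alpha\colon K\to L$ have values $\alpha_b\dashv\rho_b$. For a $1$-cell $f\colon b\to b'$ of $B$, the naturality equivalence $\alpha_{b'}K(f)\simeq L(f)\alpha_b$ has a mate
\begin{equation}\label{eq:BC}
K(f)\rho_b\longrightarrow\rho_{b'}L(f).
\end{equation}
The source and target of \eqref{eq:BC} have left adjoints $\alpha_bK(f^L)$ and $L(f^L)\alpha_{b'}$. The transformation $\alpha$ is natural with respect to the unit and counit of $f^L\dashv f$. It follows that the map induced by \eqref{eq:BC} between these left adjoints is the naturality equivalence of $\alpha$ at $f^L$. Hence \eqref{eq:BC} is invertible.

Now let $H$ be any object of $[\cP B,M]$. The functor $\alpha\circ-\colon\Hom(H,K)\to\Hom(H,L)$ is the limit of the functors $T^r(H,K)\to T^r(H,L)$ given by postcomposition with $\alpha_{b_r}$. Each of these has a right adjoint, given by postcomposition with $\rho_{b_r}$.

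These right adjoints commute with the cosimplicial structure maps. This is clear except for the last coface. There the comparison map can be tested on objects $(f_1,\dots,f_r)$ of $\bigotimes_iB(b_{i-1},b_i)$, where it is a whiskering of \eqref{eq:BC} for $f=f_r$. By \cite[Corollary 4.7.4.18]{HA}, the functor $\alpha\circ-$ therefore has a right adjoint, computed termwise. This right adjoint commutes with precomposition in $H$, as one checks in $T^0$. So $\alpha$ has a right adjoint by Recall~\ref{rec:adjoints}.
\end{proof}

\subsection{Study of $F_!\colon\cP C\to\cP D$}\label{sub:functors}

\begin{lemma}\label{lem:objects}
Let $n\geq1$, let $C$ be an enriched $n$-category, and let $u\colon\iota C\to C$ be the canonical functor. Then $u_!$ is a cover in $\PR_n$.
\end{lemma}

\begin{proof}
It has the right adjoint $u^*$. Precomposition with $u_!$ is conservative by Recall~\ref{rec:presheaves}(b), so Lemma~\ref{lem:cover} applies.
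\end{proof}

\begin{thm}\label{thm:functors}
Let $F\colon C\to D$ be a functor between enriched $n$-categories with adjoints. Then $F_!\colon\cP C\to\cP D$ is $n$-adjunctible in $\PR_n$.
\end{thm}

\begin{proof}
We induct on $n$. There is nothing to prove for $n=0$, and the case $n=1$ is Recall~\ref{rec:presheaves}(d). Let $n\geq2$.

Suppose first that $C$ is a space $X$. The unit and counit of $F_!\dashv F^*$ are $1$-cells of
\[[\cP(X\otimes X^{\op}),\PR_{n-1}]\qquad\text{and}\qquad[\cP(D\otimes D^{\op}),\PR_{n-1}],\]
respectively. By Recall~\ref{rec:presheaves}(d), their values are obtained by applying $\cP$ to the functors
\[X(x',x)\to D(Fx',Fx)\qquad\text{and}\qquad\colim_{x\in X}\,D(Fx,d)\otimes D(d',Fx)\to D(d',d).\]
By Lemma~\ref{lem:closure}, these are functors between enriched $(n-1)$-categories with adjoints. So all the values are $(n-1)$-adjunctible by induction. Since $X\otimes X^{\op}$ and $D\otimes D^{\op}$ have adjoints, Proposition~\ref{prop:pointwise} shows that the unit and counit are $(n-1)$-adjunctible. Thus $F_!$ is $n$-adjunctible.

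Now let $C$ be arbitrary and let $u\colon\iota C\to C$ be the canonical functor. By the case just treated, both $u_!$ and $F_!u_!\simeq(Fu)_!$ are $n$-adjunctible. By Lemma~\ref{lem:objects}, the morphism $u_!$ is a cover. So $F_!$ is $n$-adjunctible, by Proposition~\ref{prop:cancel} in the cocomplete $(n+1)$-category $\PR_n$.
\end{proof}

\section{Presheaves are fully dualizable}

In this section we complete the proof of the main theorem, in \S\ref{sub:main}, and compute the Serre automorphism, in \S\ref{sub:serre}. In \S\ref{sub:tft} we draw the consequences that use the cobordism hypothesis.

\subsection{$\cP C$ is $n$-dualizable}\label{sub:main}

\begin{lemma}\label{lem:spaces}
For a space $X$, the object $\cP X$ of $\PR_n$ has a dual, with $(n-1)$-adjunctible evaluation and coevaluation.
\end{lemma}

\begin{proof}
Let $p\colon X\to *$ be the projection and $\Delta\colon X\to X\times X$ the diagonal. The duality of Recall~\ref{rec:presheaves}(c) has $\ev\simeq p_!\Delta^*$ and $\coev\simeq\Delta_!p^*$. The morphisms $p_!$ and $\Delta_!$ are $n$-adjunctible by Theorem~\ref{thm:functors}. By Lemma~\ref{lem:basic}, the morphisms $p^*$ and $\Delta^*$ are $(n-1)$-adjunctible, and hence so are $\ev$ and $\coev$.
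\end{proof}

\begin{thm}\label{thm:main}
Let $n\geq1$ and let $C$ be an enriched $n$-category with adjoints. Then $\cP C$ is $n$-dualizable in $\PR_n$.
\end{thm}

\begin{proof}
The morphism $\cP(\iota C)\to\cP C$ is a cover by Lemma~\ref{lem:objects}, and it is $n$-adjunctible by Theorem~\ref{thm:functors}. By Lemma~\ref{lem:spaces}, we can apply Corollary~\ref{cor:descent}.
\end{proof}

An $E_k$-monoidal enriched $m$-category $A$ has a $k$-fold delooping $B^kA$, which is an enriched $(k+m)$-category \cite[\S6.3]{GH}. We say that $A$ \emph{has duals} if $B^kA$ has adjoints. For $k\geq1$ and $m=1$, this says that $A$ is \emph{rigid}: every object has a left and a right dual.

\begin{cor}
If $A$ is an $E_k$-monoidal enriched $m$-category with duals, then $\cP(B^kA)$ is $(k+m)$-dualizable. \qed
\end{cor}

\begin{rmk}
The dimension in Theorem~\ref{thm:main} cannot be raised. Let $n=1$, let $\cV$ be the category of vector spaces, and let $C$ have one object, with endomorphism algebra $A$. The evaluation of $\cP C$ has a right adjoint in $\PR_1$ only if $A$ is finite-dimensional.
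\end{rmk}

\subsection{The Serre automorphism}\label{sub:serre}

A $2$-dualizable object has a \emph{Serre automorphism} $S$, determined by $\ev^R\simeq(S\otimes\id)\circ\coev$; see \cite[\S4.2]{Lur}. The following extends the computation for tensor categories in \cite{DSPS}.

\begin{prop}\label{prop:serre}
Let $n\geq2$ and let $C$ be an enriched $n$-category with adjoints. The Serre automorphism of $\cP C$ satisfies $Syc\simeq yc$ for every object $c$. Under these equivalences, it acts on $\Hom(yc,yc')\simeq\cP(C(c,c'))$ by $\cP$ of the autoequivalence $f\mapsto f^{RR}$ of $C(c,c')$.
\end{prop}

\begin{proof}
Taking values in the defining equation of $S$ gives equivalences
\begin{equation}\label{eq:serre}
\Hom(yc,Syc')\simeq\Hom(yc',yc)^\vee,
\end{equation}
natural in $c$ and $c'$. Let $\tau_c=\Hom(\id_c,-)\colon\Hom(yc,yc)\to\unit$, and let $\theta_c\colon yc\to Syc$ correspond to $\tau_c$ under \eqref{eq:serre}.

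For $1$-cells $f\colon c\to c'$ and $g\colon c'\to c$ of $C$ we have
\[\Hom(g^L,f)\simeq\Hom(\id_c,gf)\simeq\Hom(f^R,g).\]
By the Yoneda lemma, $g\mapsto g^L$ is thus an equivalence $C(c',c)\to C(c,c')^{\op}$, with inverse $f\mapsto f^R$. By naturality of \eqref{eq:serre} in the first variable, the morphism
\[\theta_c\circ-\colon\Hom(yc',yc)\to\Hom(yc',Syc)\simeq\Hom(yc,yc')^\vee\]
is adjoint to the pairing $(g,f)\mapsto\tau_c(gf)$. So it is $\cP$ of the equivalence $g\mapsto g^L$. As $c'$ is arbitrary, $\theta_c$ is invertible.

Put $S'f=\theta_{c'}^{-1}\circ Sf\circ\theta_c$. Naturality of \eqref{eq:serre} in the second variable gives an equivalence of pairings $\tau_c(gf)\simeq\tau_{c'}(S'f\circ g)$. As functors of $g$, the left side is corepresented by $f^R$, and $\tau_{c'}(f'g)$ is corepresented by $f'^L$. Both pairings are perfect. Hence $S'$ is $\cP$ of the composite of $f\mapsto f^R$ with the inverse of $f'\mapsto f'^L$, which is $f\mapsto f^{RR}$.
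\end{proof}

\subsection{Field theories and orthogonal symmetry}\label{sub:tft}

This subsection, and no other, depends on the cobordism hypothesis. We use it as stated by Lurie, whose published proof is a detailed outline.

\begin{recall}[{\cite[Theorem 2.4.6, Corollary 2.4.10, \S4.2]{Lur}}]\label{rec:CH}
Let $\cE$ be a symmetric monoidal higher category. Evaluation at the point is an equivalence from the space of symmetric monoidal functors $\Bord_n\to\cE$ to the space of $n$-dualizable objects of $\cE$. In particular, $O(n)$ acts on the latter space, naturally in $\cE$. A reflection acts by passing to the dual, and a generator of $\pi_1SO(2)$ acts by the Serre automorphism.
\end{recall}

\begin{recall}[{\cite[\S\S5--7]{JFS}}]\label{rec:JFS}
There is a simplicial object $[r]\mapsto\cE^{[r]}$ in symmetric monoidal higher categories, satisfying the Segal condition. The objects of $\cE^{[r]}$ are the chains of $r$ composable morphisms of $\cE$, and its morphisms are the oplax transformations. An object $f\colon x\to y$ of $\cE^{[1]}$ is $n$-dualizable if and only if $x$ and $y$ are $n$-dualizable and $f$ is $n$-adjunctible. Its dual is then $(f^R)^\vee\colon x^\vee\to y^\vee$.
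\end{recall}

\begin{cor}\label{cor:tft}
Every enriched $n$-category $C$ with adjoints determines a unique framed field theory
\[Z_C\colon\Bord_n\to\PR_n\qquad\text{with}\qquad Z_C(\mathrm{pt})\simeq\cP C.\]
Its values on closed $n$-manifolds are objects of $\cV$. A functor $C\to D$ induces a symmetric monoidal oplax transformation $Z_C\to Z_D$, coherently with composition. In particular, each object of $C$ gives a boundary condition, that is, such a transformation from the trivial theory to $Z_C$.
\end{cor}

\begin{proof}
By Theorems~\ref{thm:functors} and~\ref{thm:main} and Recall~\ref{rec:JFS}, the functor $\cP$ sends a chain of $r$ functors to an $n$-dualizable object of $\PR_n^{[r]}$, naturally in $[r]$. Now apply Recall~\ref{rec:CH}. The claim on closed manifolds follows by applying Recall~\ref{rec:cocomplete}(d) $n$ times. An object of $C$ is a functor from the unit of $\Cat_n$.
\end{proof}

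\begin{notation}
Let $\cD_n$ be the category of $n$-dualizable objects of $\PR_n$ and $n$-adjunctible morphisms. Let $\mathrm{Mor}_n\subseteq\cD_n$ be the full subcategory on the objects $\cP C$, where $C$ has adjoints. By the main theorem, $\cP$ is an essentially surjective functor from enriched $n$-categories with adjoints to $\mathrm{Mor}_n$. Two such categories are \emph{Morita equivalent} if they have equivalent images.
\end{notation}

\begin{cor}\label{cor:action}
The group $O(n)$ acts on $\mathrm{Mor}_n$. A reflection sends $\cP C$ to $\cP(C^{\op})$ and $F_!$ to $(F^{\op})_!$. For $n\geq2$, a generator of $\pi_1SO(2)$ acts by double adjoints, as in Proposition~\ref{prop:serre}.
\end{cor}

\begin{proof}
By Recall~\ref{rec:JFS}, the nerve of $\cD_n$ is the simplicial space of $n$-dualizable objects of $\PR_n^{[\bullet]}$. So $O(n)$ acts on $\cD_n$ by Recall~\ref{rec:CH}. The connected group $SO(n)$ preserves every full subcategory that is closed under equivalences. A reflection sends $\cP C$ to its dual $\cP(C^{\op})$, and $F_!$ to $(F^*)^\vee\simeq(F^{\op})_!$. Hence it preserves $\mathrm{Mor}_n$. The last claim is Proposition~\ref{prop:serre}.
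\end{proof}

For monoidal $1$-categories the Morita ambiguity can be removed. Recall that a $\cV$-enriched category $A$ is \emph{Cauchy complete} if every presheaf $W$ for which $\Hom(W,-)$ preserves colimits and tensors is representable. For spaces this means that idempotents split.

\begin{cor}\label{cor:rigid}
For $k\geq1$, the group $O(k+1)$ acts on the category of Cauchy complete rigid $E_k$-monoidal $\cV$-enriched categories. A reflection acts by reversing one of the $k$ multiplications.
\end{cor}

\begin{proof}
Let $n=k+1$. The unit of $\cD_n$ is a homotopy fixed point, by naturality of the action. So $O(n)$ acts on the coslice $\unit/\cD_n$. Send $A$ to the morphism $\unit\to\cP(B^kA)$ given by the base point. By the main theorem, this defines a functor to $\unit/\cD_n$. We claim that it is fully faithful.

Morphisms $\cP(B^kA)\to\cP(B^kA')$ under $\unit$ in $\PR_n$ are pointed enriched functors $B^kA\to\cP(B^kA')$. The $k$-fold endomorphism object of the base point in the target is $\cP A'$. By delooping \cite[\S6.3]{GH}, these pointed functors are the $E_k$-monoidal functors $A\to\cP A'$.

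As $A$ is rigid, such a functor takes values in dualizable objects $W$. For these we have $\Hom(W,-)\simeq\Hom(\unit,W^\vee\otimes-)$. This functor preserves colimits and tensors, because the unit of $\cP A'$ is representable. As $A'$ is Cauchy complete, $W$ is representable. So the morphisms under $\unit$ are exactly the $E_k$-monoidal functors $A\to A'$. All of them are $n$-adjunctible by Theorem~\ref{thm:functors}, and the claim follows.

The essential image is preserved by $SO(n)$, since this group is connected. By Corollary~\ref{cor:action}, a reflection replaces the pointed category $B^kA$ by $(B^kA)^{\op}$. The latter is the delooping of $A$ with its first multiplication reversed, so the essential image is preserved by $O(n)$.
\end{proof}

\section{Existence results for adjoints}\label{sec:existence}

In this section we supply the two base cases used in Section~\ref{sec:descent}. In \S\ref{sub:base1} the adjoint is built as a geometric realization, and in \S\ref{sub:base2} as a Kleisli object. Both proofs use only the results of \S\ref{sub:covers}, and neither needs an adjoint functor theorem.

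\subsection{Adjoints from realizations}\label{sub:base1}

\begin{prop}\label{prop:base1}
Let $M$ be a cocomplete $j$-category with $j\geq2$. Let $u\colon x\to y$ be a cover and $f\colon y\to z$ a $1$-cell. If $fu$ has a right adjoint, then so does $f$.
\end{prop}

\begin{proof}
Let $v$ and $g$ be the right adjoints of $u$ and $fu$. Fix $h\colon t\to z$, and write
\[U\colon\Hom(t,x)\rightleftarrows\Hom(t,y)\colon V\]
for postcomposition with $u$ and $v$ on underlying categories. The presheaf of spaces $\Phi=\Map(f\circ-,h)$ on $\Hom(t,y)$ sends small colimits to limits. Its restriction $U^*\Phi$ is represented by $gh$. We show that $\Phi$ is representable.

The adjunction $\Lan_U\dashv U^*$ between presheaf categories gives an augmented simplicial presheaf
\[(\Lan_UU^*)^{\bullet+1}\Phi\longrightarrow\Phi,\]
which splits after applying $U^*$. The functors $\Lan_U$ and $U^*$ preserve representables, on which they act by $U$ and $V$. So the simplicial presheaf is represented by a simplicial object $p_\bullet$ of $\Hom(t,y)$. Put $p=|p_\bullet|$. Since $\Phi(p)\simeq\lim\Phi(p_\bullet)$, the augmentation defines a map $\pi\colon\Map(-,p)\to\Phi$.

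The augmented simplicial object $Vp_\bullet\to gh$ is split, and $V$ preserves realizations. Hence $Vp\simeq gh$, and $U^*\pi$ is an equivalence. As $u$ is a cover, every object of $\Hom(t,y)$ is a realization of objects in the image of $U$. So $\pi$ is an equivalence.

Thus $f\circ-$ has a right adjoint $R_t$, and $vR_t(h)\simeq gh$. For $s\colon t'\to t$, consider the canonical map $R_t(h)s\to R_{t'}(hs)$. The conservative functor $v\circ-$ sends it to the corresponding map for $fu$, which is invertible. We conclude by Recall~\ref{rec:adjoints}.
\end{proof}

\subsection{Adjoints from Kleisli objects}\label{sub:base2}

\begin{prop}\label{prop:base2}
Let $M$ be a cocomplete $j$-category with $j\geq3$. Let $g,w\colon a\to b$ be $1$-cells, and let $\alpha\colon g\to w$ be a cover in $\Hom(a,b)$. If $g$ has a right adjoint, then so does $w$.
\end{prop}

\begin{proof}
Let $\beta$ be the right adjoint of $\alpha$. For $p\colon t\to a$ and $h\colon t\to b$, consider the underlying categories
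\[\Phi(p,h)=\Hom(wp,h)\qquad\text{and}\qquad\Psi(p,h)=\Hom(gp,h)\simeq\Hom(p,g^Rh).\]
Precomposition with $\beta p$ and $\alpha p$ gives an adjunction
\[\beta^*\colon\Psi(p,h)\rightleftarrows\Phi(p,h)\colon\alpha^*.\]
It is natural in $p$ and $h$, and compatible with precomposition by $1$-cells $t'\to t$. It is monadic by Lemma~\ref{lem:cover}, because $\alpha p$ is a cover.

We first construct the candidate adjoint. Take $t=b$ and $h=\id_b$. Then $\Phi(-,\id_b)$ and $\Psi(-,\id_b)$ are presheaves of categories on the $2$-category $\Hom(b,a)$, and the second is represented by $g^R$. By the Yoneda lemma, the monad $\alpha^*\beta^*$ comes from a monad on $g^R$. Let $q\colon g^R\to c$ be its Kleisli object.

By Lemmas~\ref{lem:kleisli} and~\ref{lem:cover}, the presheaf $\Hom(-,c)$ is monadic over $\Psi(-,\id_b)$, with the same monad. So there is an equivalence
\begin{equation}\label{eq:EM}
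\Hom(-,c)\simeq\Phi(-,\id_b)
\end{equation}
that commutes with the forgetful functors, and hence with the free functors. Let $e\colon wc\to\id_b$ be the image of $\id_c$.

We now show that $e$ is a counit. For arbitrary $t$, $p$ and $h$, it induces a functor
\[\theta\colon\Hom(p,ch)\to\Phi(p,h),\qquad\lambda\mapsto eh\circ w\lambda.\]
Since $qh$ is a cover, the source is monadic over $\Psi(p,h)$, via postcomposition with $q^Rh$. By \eqref{eq:EM} we have $e\circ\alpha c\simeq\eps_g\circ gq^R$, so $\theta$ commutes with the forgetful functors.

By \cite[Corollary 4.7.3.16]{HA}, the functor $\theta$ is an equivalence provided that the resulting comparison of free algebras
\[\beta^*\mu\longrightarrow\theta(qh\circ\mu)\]
is invertible for every $\mu\colon p\to g^Rh$. This comparison is obtained from the one for $t=b$, $h=\id_b$, $p=g^R$ and $\mu=\id$, by whiskering with $h$ and precomposing with $\mu$. That one is invertible by \eqref{eq:EM}. So $\theta$ is always an equivalence, and $e$ exhibits $w\dashv c$ by Recall~\ref{rec:adjoints}.
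\end{proof}

\begin{thebibliography}{MWW22}

\bibitem[Ara17]{Ara} M.~Ara\'ujo, \emph{Coherence for 3-dualizable objects}, D.Phil. thesis, University of Oxford, 2017.

\bibitem[AF17]{AF} D.~Ayala and J.~Francis, \emph{The cobordism hypothesis}, arXiv:1705.02240.

\bibitem[BR13]{BR} J.~E.~Bergner and C.~Rezk, \emph{Comparison of models for $(\infty,n)$-categories, I}, Geom. Topol. \textbf{17} (2013).

\bibitem[Ber20]{Ber} J.~D.~Berman, \emph{Enriched infinity categories I: enriched presheaves}, arXiv:2008.11323.

\bibitem[BJS21]{BJS} A.~Brochier, D.~Jordan, and N.~Snyder, \emph{On dualizability of braided tensor categories}, Compos. Math. \textbf{157} (2021).

\bibitem[CKW87]{CKW} A.~Carboni, S.~Kasangian, and R.~Walters, \emph{An axiomatics for bicategories of modules}, J. Pure Appl. Algebra \textbf{45} (1987).

\bibitem[D\'ec23]{Dec} T.~D.~D\'ecoppet, \emph{On the dualizability of fusion 2-categories}, arXiv:2311.16827.

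\bibitem[DSPS20]{DSPS} C.~L.~Douglas, C.~Schommer-Pries, and N.~Snyder, \emph{Dualizable tensor categories}, Mem. Amer. Math. Soc. \textbf{268} (2020).

\bibitem[F$^+$24]{Dag} G.~Ferrer, B.~Hungar, T.~Johnson-Freyd, C.~Krulewski, L.~M\"uller, Nivedita, D.~Penneys, D.~Reutter, C.~Scheimbauer, L.~Stehouwer, and C.~Vuppulury, \emph{Dagger $n$-categories}, arXiv:2403.01651.

\bibitem[GJF19]{GJF} D.~Gaiotto and T.~Johnson-Freyd, \emph{Condensations in higher categories}, arXiv:1905.09566.

\bibitem[GR17]{GR} D.~Gaitsgory and N.~Rozenblyum, \emph{A study in derived algebraic geometry, Vol. I}, Math. Surveys Monogr. 221, Amer. Math. Soc., 2017.

\bibitem[GH15]{GH} D.~Gepner and R.~Haugseng, \emph{Enriched $\infty$-categories via non-symmetric $\infty$-operads}, Adv. Math. \textbf{279} (2015).

\bibitem[GS18]{GS} O.~Gwilliam and C.~Scheimbauer, \emph{Duals and adjoints in higher Morita categories}, arXiv:1804.10924.

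\bibitem[Hau15]{Hau15} R.~Haugseng, \emph{Rectification of enriched $\infty$-categories}, Algebr. Geom. Topol. \textbf{15} (2015).

\bibitem[Hau21]{Hau21} R.~Haugseng, \emph{On lax transformations, adjunctions, and monads in $(\infty,2)$-categories}, High. Struct. \textbf{5} (2021).

\bibitem[Hei23]{Hei} H.~Heine, \emph{An equivalence between enriched $\infty$-categories and $\infty$-categories with weak action}, Adv. Math. \textbf{417} (2023).

\bibitem[Hin20]{Hin} V.~Hinich, \emph{Yoneda lemma for enriched $\infty$-categories}, Adv. Math. \textbf{367} (2020).

\bibitem[Hin23]{Hin23} V.~Hinich, \emph{Colimits in enriched $\infty$-categories and Day convolution}, Theory Appl. Categ. \textbf{39} (2023).

\bibitem[JFS17]{JFS} T.~Johnson-Freyd and C.~Scheimbauer, \emph{(Op)lax natural transformations, twisted quantum field theories, and ``even higher'' Morita categories}, Adv. Math. \textbf{307} (2017).

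\bibitem[Lur09]{Lur} J.~Lurie, \emph{On the classification of topological field theories}, Current Developments in Mathematics 2008, Int. Press, 2009.

\bibitem[Lur17]{HA} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem[MW12]{MW} S.~Morrison and K.~Walker, \emph{Blob homology}, Geom. Topol. \textbf{16} (2012).

\bibitem[MWW22]{MWW} S.~Morrison, K.~Walker, and P.~Wedrich, \emph{Invariants of 4-manifolds from Khovanov--Rozansky link homology}, Geom. Topol. \textbf{26} (2022).

\bibitem[MRR22]{MRR} L.~Moser, N.~Rasekh, and M.~Rovelli, \emph{A homotopy coherent nerve for $(\infty,n)$-categories}, arXiv:2208.02745.

\bibitem[RZ25]{RZ} D.~Reutter and M.~Zetto, \emph{Enriched $\infty$-categories as marked module categories}, arXiv:2501.07697.

\bibitem[RV16]{RV} E.~Riehl and D.~Verity, \emph{Homotopy coherent adjunctions and the formal theory of monads}, Adv. Math. \textbf{286} (2016).

\bibitem[SS23]{SS} C.~Scheimbauer and W.~Stewart, \emph{Relative field theories via relative dualizability}, arXiv:2312.05051.

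\bibitem[Ste20]{Ste} G.~Stefanich, \emph{Presentable $(\infty,n)$-categories}, arXiv:2011.03035.

\bibitem[Wal06]{Wal} K.~Walker, \emph{TQFTs}, notes, 2006.

\end{thebibliography}

\end{document}
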